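\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathcal{E}}

\begin{document}
\title[Unique factorization of hyperfinite factors]{Prime non-singular transformations and unique factorization of hyperfinite factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a continuum of hyperfinite factors of type $III_0$, none of which is a tensor product of two factors of type $III$, and we prove that their tensor products have unique prime factorization. They come from ergodic transformations with Krieger's property A. We also show that every properly ergodic flow has a time change whose hyperfinite factor is prime in this sense, and that an infinitely divisible hyperfinite factor need not be ITPFI.
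\end{abstract}
\maketitle

\section{Introduction}

The first ergodic transformations not orbit equivalent to a product odometer were found by Krieger \cite{K1}, by means of his property A. Connes and Woods \cite{CW} then identified the obstruction: an injective factor of type $III_0$ is ITPFI exactly when its flow of weights is approximately transitive (AT). Further examples of non-product type are due to Dooley and Hamachi \cite{DH} and to Giordano and Handelman \cite{GH}. Munteanu \cite{Mu} proved that an example from \cite{GH} has property A, so this property does not force product type.

These results exclude one way of assembling a system from independent pieces, namely as an infinite product of finite ones. They do not decide whether a hyperfinite system can fail to be a product altogether. Injective factors of type $III$ absorb the hyperfinite $II_1$ factor, so this has to be asked modulo semifinite factors. We call a factor $M$ of type $III$ \emph{$III$-prime} if in every decomposition $M\simeq N_1\otimes N_2$ one of the $N_i$ is semifinite. If the Krieger factor of $T$ is $III$-prime, then the orbit relation of $T$ is not a product of two relations of type $III$.

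An ITPFI factor is never $III$-prime. Indeed, it is of type $III$ exactly when a certain series, with one term for each matrix algebra, diverges \cite{Mo}, and such a series splits into two divergent subseries. Tensor squares and tensor roots of injective factors were studied in \cite{GS} and \cite{GSW}, but we know of no earlier example of a $III$-prime injective factor. Primeness and unique factorization are familiar for non-amenable factors, from the work of Ge \cite{Ge}, Ozawa and Popa \cite{OP}, and Houdayer and Isono \cite{HI}. In this paper we show that both occur among injective factors.

\begin{theorem}\label{A}
There are ergodic non-singular transformations $T_\theta$, $\theta\in\{0,1\}^{\N}$, of type $III_0$ and with property A, whose Krieger factors $M_\theta$ satisfy the following, for all $\theta_1,\dots,\theta_n$, not necessarily distinct.
\begin{enumerate}
\item[(i)] If $M_{\theta_1}\otimes\cdots\otimes M_{\theta_n}\simeq N_1\otimes N_2$, there is a partition $\{1,\dots,n\}=I_1\sqcup I_2$ such that $N_i\simeq\bigotimes_{j\in I_i}M_{\theta_j}$ if $I_i\neq\emptyset$, and $N_i$ is semifinite if $I_i=\emptyset$. In particular, $M_\theta$ is $III$-prime.
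\item[(ii)] $M_{\theta_1}\otimes\cdots\otimes M_{\theta_n}\simeq M_{\theta'_1}\otimes\cdots\otimes M_{\theta'_l}$ if and only if $l=n$ and the two lists agree up to order.
\item[(iii)] $M_{\theta_1}\otimes\cdots\otimes M_{\theta_n}$ is of type $III_0$ and is not ITPFI.
\end{enumerate}
\end{theorem}

Primeness is not confined to special examples.

\begin{theorem}\label{B}
Every properly ergodic non-singular flow has a time change $F$ such that any factor whose flow of weights has $F$ as a quotient is $III$-prime. In particular, the injective factor with flow of weights $F$ is $III$-prime.
\end{theorem}

Our method also treats infinite products. Berendschot and Vaes \cite{BV} showed that the associated flows of ergodic non-singular Bernoulli shifts are AT and infinitely divisible, that is, they have tensor roots of all orders. The second property turns out not to imply the first.

\begin{theorem}\label{C}
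There are pairwise non-isomorphic injective factors $Q_r$ of type $III_0$, indexed by the positive rationals, such that $Q_r\otimes Q_s\simeq Q_{r+s}$ and no tensor factor of type $III$ of $Q_r$ is ITPFI.
\end{theorem}

The idea is that a tensor splitting fills the orbits of the flow of weights with parallelograms $z$, $z+a$, $z+b$, $z+a+b$. In Section 3 we build transformations from families of random paths, in such a way that parallelograms of return times satisfy an identity between sets of edges. In Section 4 we show that this identity survives a limit in which the opposite corners become independent. It then assigns each whole path to one side of the splitting. Sections 5 and 6 deduce the three theorems.

Lacunary and Sidon-type return times are a standard device in infinite ergodic theory (see \cite{VR} for a recent use), and Section 6 uses Vershik's adic representation \cite{V}. The difference from rank one constructions is that our return times record \emph{edges}, which tie each level of the construction to the next.

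\section{Preliminaries}

All measure spaces are standard, all actions are non-singular, and all factors have separable predual. A \emph{quotient map} between two ergodic actions is an equivariant Borel map under which null sets have null preimages. By ergodicity, it carries one measure class onto the other. An ergodic flow is \emph{properly ergodic} if it has no conull orbit.

Let $T$ be ergodic on $(X,\mu)$. For $x'=T^nx$ put $D(x,x')=\frac{d\mu\circ T^n}{d\mu}(x)$. The \emph{associated flow} of $T$ is the translation in $t$ on the space of ergodic components of the relation $(x,t)\sim(x',t+\log D(x,x'))$ on $X\times\R$.

\begin{definition}[\cite{K1}]
$T$ has \emph{property A} if, for some measure in the class of $\mu$ (again denoted by $\mu$) and some $\eta,\delta>0$, every set of positive measure contains a set $B$ of positive measure with $\limsup_{s\to\infty}\mu(K(B,s))>\eta\mu(B)$. Here $K(B,s)$ is the set of $x\in B$ whose orbit contains a point $x'\in B$ with $e^{s-\delta}<|\log D(x,x')|<e^{s+\delta}$.
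\end{definition}

Let $F$ and $G$ be ergodic flows on $X$ and $Y$. Their \emph{joint flow} $F\otimes G$ is the ergodic flow induced by $F_t\times\mathrm{id}$ on the space of ergodic components of $(F_t\times G_{-t})_{t\in\R}$. For ergodic transformations, $T\otimes S$ is defined in the same way, using $T\times S^{-1}$. It comes with a map $\pi$ defined on $X\times Y$ such that
\begin{equation}\label{equi}
\pi(T^ax,S^by)=(T\otimes S)^{a+b}\pi(x,y).
\end{equation}
We use the following published results.
\begin{enumerate}
\item[(F1)] The flow of weights of $N_1\otimes N_2$ is the joint flow of the flows of weights of $N_1$ and $N_2$. A factor is semifinite if and only if its flow of weights is the translation on $\R$, and it is of type $III_0$ if and only if this flow is properly ergodic \cite{CT}.
\item[(F2)] The Krieger factor of $T$ is injective, and its flow of weights is the associated flow of $T$. Every properly ergodic flow is the flow of weights of exactly one injective factor \cite{C,K2}.
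\item[(F3)] The flow of weights of an ITPFI factor of type $III_0$ is AT \cite{CW}. That is, given finitely many absolutely continuous finite positive measures, there is one such measure $f$ such that each of them is approximated in norm, to a prescribed accuracy, by a positive linear combination of translates of $f$.
\end{enumerate}

We write $T^\sharp$ for the suspension flow of $T$ under the constant function $\log2$. The next lemma reduces our problem from flows to transformations.

\begin{lemma}\label{susp}
Let $T,S,U$ be ergodic transformations and let $F,G$ be ergodic flows.
\begin{enumerate}
\item[(i)] $T^\sharp\otimes S^\sharp\simeq(T\otimes S)^\sharp$.
\item[(ii)] $U^\sharp$ is a quotient of (resp.\ isomorphic to) $T^\sharp$ if and only if $U$ is a quotient of (resp.\ isomorphic to) $T$.
\item[(iii)] If $U^\sharp$ is a quotient of $F\otimes G$, then $F$ and $G$ are such suspensions.
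\end{enumerate}
\end{lemma}

\begin{proof}
Every orbit of $T^\sharp_t\times S^\sharp_{-t}$ meets the set where the second height is zero, and the first return map to this set is $(x,s,y,0)\mapsto(Tx,s,S^{-1}y,0)$. This gives (i).

An ergodic flow is a suspension under $\log2$ exactly when $2\pi/\log2$ is an eigenvalue, and the eigenfunction is unique up to a constant. Hence a quotient map $T^\sharp\to U^\sharp$, composed with a suitable element of the flow, preserves heights. It then has the form $(x,s)\mapsto(\sigma x,s)$, which gives (ii).

In (iii), the eigenfunction of $U^\sharp$ lifts to a function $f$ of modulus one with $f(F_sx,G_ty)=e^{2\pi i(s+t)/\log2}f(x,y)$. Almost all sections of $f$ are eigenfunctions of $F$ and of $G$.
\end{proof}

\section{Construction of the transformations $U(P)$}

Fix a graph with disjoint countable sets of vertices $V_k$, $k\geqslant0$, and a countable set of edges $\E$, each going from some level $V_k$ to $V_{k+1}$. Fix also a \emph{weight} $w:\E\to\Z$ with the following property:
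\begin{equation}\label{diss}
\text{if $d:\E\to\{0,\pm1,\pm2\}$ has finite support and }\sum_ed(e)w(e)=0,\text{ then }d=0.
\end{equation}
For example, $w(e_i)=5^i$ will do, for any enumeration of $\E$. The part of a path \emph{above level $K$} consists of its edges with source at level at least $K$, together with their endpoints. Two infinite paths are \emph{tail equivalent} if they agree above some level.

\begin{definition}
A \emph{particle} $p$ is a Borel set $\Omega_p$ of infinite paths starting at a fixed level $b(p)$, with a probability measure $m_p$ for which tail equivalence on $\Omega_p$ is non-singular and ergodic. A \emph{population} is a countable family $P$ of particles, repetitions allowed, such that $\{p\in P:b(p)\leqslant k\}$ is finite for every $k$ and
\begin{equation}\label{sparse}
\sum_{v}\Big(\sum_{p\in P}m_p\{\text{paths through }v\}\Big)^2<\infty,
\end{equation}
where $v$ runs over all vertices.
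\end{definition}

Subfamilies of populations, and disjoint unions of two populations, are populations. Let $(\Omega(P),m)=\prod_{p\in P}(\Omega_p,m_p)$. Its points are \emph{families} $\omega=(\omega_p)_{p\in P}$ of paths. We write $\omega\sim\omega'$ if there is a level above which $\omega_p$ and $\omega'_p$ agree for all $p$. Equivalently, finitely many paths have been changed within their tail classes. This relation is non-singular, and it is ergodic by the zero--one law. For $\omega\sim\omega'$ define the cocycle
\[
h(\omega,\omega')=\sum_{p\in P}\Big(\sum_{e\in\omega'_p\setminus\omega_p}w(e)-\sum_{e\in\omega_p\setminus\omega'_p}w(e)\Big).
\]

\begin{lemma}\label{generic}
Let $P$ be a population.
\begin{enumerate}
\item[(i)] For $m\times m$-almost every $(\omega,\omega')$, all the paths of $\omega$ and of $\omega'$ are pairwise vertex-disjoint above some level.
\item[(ii)] There are a set $E\subseteq\Omega(P)$ of positive measure and a level $K_0$ such that all $\omega\in E$ agree up to level $K_0$, and the paths of each $\omega\in E$ are pairwise vertex-disjoint above $K_0$.
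\item[(iii)] For $\omega\in E$, let $\Phi(\omega)\in\{0,1\}^{\E}$ be the indicator of the set of edges of $\omega$ above $K_0$. If $\omega\sim\omega'$ are in $E$, then
\begin{equation}\label{hphi}
h(\omega,\omega')=\sum_{e\in\E}\big(\Phi(\omega')(e)-\Phi(\omega)(e)\big)w(e),
\end{equation}
and this vanishes only if $\omega=\omega'$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{sparse} and independence, the expected number of vertices lying on two of the paths is finite. This gives (i). Then (ii) follows, since a family has only countably many possible initial parts up to a given level.

Formula \eqref{hphi} follows from (ii). If the sum vanishes, then $\Phi(\omega)=\Phi(\omega')$ by \eqref{diss}. The paths of $\omega$ above $K_0$ are the connected components of this set of edges, and so are those of $\omega'$. Since $\omega_p$ and $\omega'_p$ eventually agree, they give the same component. Thus $\omega=\omega'$.
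\end{proof}

We discard the null set of families that are not equivalent to a point of $E$. Let $W(P)$ be the quotient of $\Omega(P)\times\Z$ by the relation which identifies $(\omega,n)$ with $(\omega',n-h(\omega,\omega'))$ whenever $\omega\sim\omega'$. Denote the class of $(\omega,n)$ by $[\omega,n]$, and set
\[
U(P)[\omega,n]=[\omega,n+1].
\]
By Lemma \ref{generic}(iii), each map $\omega\mapsto[\omega,n]$ is injective on $E$, and the images cover $W(P)$. Thus $W(P)$ is a standard Borel space, with a measure class inherited from $m$. The transformation $U(P)$ is ergodic and has no periodic points. It is the Mackey range of $h$.

We identify $E$ with $\{[\omega,0]:\omega\in E\}$. We also fix a Borel map $z\mapsto\omega(z)$ from $W(P)$ to $E$ which is the identity on $E$ and satisfies $z=[\omega(z),n]$ for some $n$. Then $\omega(U(P)z)\sim\omega(z)$, and the law of $\omega(z)$ is absolutely continuous with respect to $m$. Moreover,
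\begin{equation}\label{return}
\text{if $\omega,\omega'\in E$ and $U(P)^a\omega=\omega'$, then $\omega\sim\omega'$ and $h(\omega,\omega')=a$.}
\end{equation}

For $P=\emptyset$ we obtain the translation on $\Z$. For $P\neq\emptyset$, the measure $m$ is non-atomic by \eqref{sparse}, so $U(P)^\sharp$ is properly ergodic. In this case we let $M(P)$ be the injective factor with flow of weights $U(P)^\sharp$.

\begin{lemma}\label{join}
Let $P=P_1\sqcup P_2$. The fibres of the map
\[
J:W(P_1)\times W(P_2)\to W(P),\qquad J([\xi,n_1],[\zeta,n_2])=[(\xi,\zeta),n_1+n_2],
\]
are the orbits of $U(P_1)\times U(P_2)^{-1}$. Hence $U(P_1)\otimes U(P_2)\simeq U(P)$.
\end{lemma}

\begin{proof}
The map is well defined and constant on these orbits, because
\[
h((\xi,\zeta),(\xi',\zeta'))=h(\xi,\xi')+h(\zeta,\zeta').
\]
If two points have the same image, then their first coordinates lie in one orbit, and so do their second coordinates. They therefore differ by some $U(P_1)^a\times U(P_2)^b$. Since $U(P)$ has no periodic points, $a+b=0$.
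\end{proof}

\section{$U(P)$ splits only along its particles}

We begin with a lemma which turns information along orbits into information about independent points. For a map $\Psi$ on $X\times Y$, write
\[
\Box\Psi(x,x',y,y')=\big(\Psi(x,y),\Psi(x',y),\Psi(x,y'),\Psi(x',y')\big).
\]

\begin{lemma}\label{box}
Let $T$ and $S$ be ergodic transformations of probability spaces $(X,\mu)$ and $(Y,\nu)$, possibly atomic. Let $\Psi$ be a Borel map from $X\times Y$ to a compact metric space $Z$, let $C\subseteq Z^4$ be closed, and let $G\subseteq X\times Y$ have positive measure. Suppose that, for almost every $(x,y)$ and all $a,b\in\Z$,
\[
\{x,T^ax\}\times\{y,S^by\}\subseteq G\quad\Longrightarrow\quad\Box\Psi(x,T^ax,y,S^by)\in C.
\]
Then $\Box\Psi\in C$ on a set of positive $\mu\times\mu\times\nu\times\nu$-measure.
\end{lemma}

\begin{proof}
Approximating $G$ by finite unions of rectangles, we find $A\subseteq X$ and $B\subseteq Y$ with $(\mu_A\times\nu_B)(G)>7/8$, where $\mu_A$ and $\nu_B$ are the normalized restrictions.

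The orbit relation of $T$ restricted to $A$ is an increasing union of finite Borel relations. Let $\mathcal F_n$ be the $\sigma$-algebra of sets invariant under the $n$-th of them, and let $\mu_n$ be the relatively independent product of $\mu_A$ with itself over $\mathcal F_n$. Both marginals of $\mu_n$ equal $\mu_A$, and $\mu_n$ is carried by pairs in the same $T$-orbit. By ergodicity, $\bigcap_n\mathcal F_n$ is trivial. The reverse martingale theorem then gives
\begin{equation}\label{indep}
\mu_n(A_1\times A_2)\longrightarrow\mu_A(A_1)\mu_A(A_2)\qquad\text{for all Borel }A_1,A_2\subseteq A.
\end{equation}
Define $\nu_n$ on $B\times B$ in the same way.

Under $\mu_n\times\nu_n$, each of the four points $(x,y)$, $(x',y)$, $(x,y')$, $(x',y')$ has law $\mu_A\times\nu_B$. With probability greater than $1/2$ all four lie in $G$, and then $\Box\Psi\in C$.

Let $f_1,\dots,f_4$ be bounded Borel functions on $A\times B$. We claim that
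\[
\int f_1(x,y)f_2(x',y)f_3(x,y')f_4(x',y')\,d\mu_n(x,x')\,d\nu_n(y,y')
\]
converges to the same integral taken with respect to $\mu_A^2\times\nu_B^2$. For indicators of rectangles this follows from \eqref{indep} and its analogue for $\nu_n$. In general, approximate each $f_i$ in $L^1(\mu_A\times\nu_B)$ by linear combinations of such indicators, with the same supremum bound. The error is uniform in $n$, because the laws of the four points do not depend on $n$. This proves the claim.

Consequently, the law of $\Box\Psi$ under $\mu_n\times\nu_n$ converges weakly to its law under $\mu_A^2\times\nu_B^2$. Since $C$ is closed, the limit gives it mass at least $1/2$.
\end{proof}

We can now prove the result on which everything else rests.

\begin{theorem}\label{split}
Let $P$ be a population and let $T$, $S$ be ergodic transformations. If $U(P)$ is a quotient of $T\otimes S$, there is a partition $P=P_1\sqcup P_2$ such that $U(P_1)$ is a quotient of $T$ and $U(P_2)$ is a quotient of $S$. If $U(P)\simeq T\otimes S$, the partition can be chosen so that $T\simeq U(P_1)$ and $S\simeq U(P_2)$.
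\end{theorem}

\begin{proof}
Write $U=U(P)$. By \eqref{equi}, we have a map $\pi:X\times Y\to W(P)$ which carries the product measure class onto that of $W(P)$ and satisfies $\pi(T^ax,S^by)=U^{a+b}\pi(x,y)$. Put $\omega(x,y)=\omega(\pi(x,y))$. For a quadruple $(x,x',y,y')$, let
\[
\omega^{00}=\omega(x,y),\quad\omega^{10}=\omega(x',y),\quad\omega^{01}=\omega(x,y'),\quad\omega^{11}=\omega(x',y').
\]
The group $\Z^4$ acts ergodically on quadruples, by $T,T,S,S$ on the separate coordinates. This action preserves the $\sim$-class of each $\omega^{ij}$.

\smallskip
\noindent\textbf{Step 1: an identity between edges.}
Let $G=\pi^{-1}(E)$. Suppose that $x'=T^ax$, $y'=S^by$, and that the four points lie in $G$. By \eqref{return},
\[
h(\omega^{00},\omega^{10})=a=h(\omega^{01},\omega^{11}).
\]
Formula \eqref{hphi} and property \eqref{diss} then give
\begin{equation}\label{par}
\Phi(\omega^{00})+\Phi(\omega^{11})=\Phi(\omega^{10})+\Phi(\omega^{01}).
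\end{equation}
This is a closed condition in $(\{0,1\}^{\E})^4$. By Lemma \ref{box}, it holds on a set of quadruples of positive product measure. The event that \eqref{par} holds at all edges above some level is $\Z^4$-invariant, so it has full measure.

\smallskip
\noindent\textbf{Step 2: each path goes to one side.}
Under the product measure, $\omega^{00}$ and $\omega^{11}$ are independent and have absolutely continuous laws. The same is true of $\omega^{10}$ and $\omega^{01}$. By Step 1 and Lemma \ref{generic}(i), for almost every quadruple there is a level $K\geqslant K_0$ above which:
\begin{itemize}
\item the paths of $\omega^{00}$ and $\omega^{11}$ are pairwise vertex-disjoint;
\item the paths of $\omega^{10}$ and $\omega^{01}$ are pairwise vertex-disjoint;
\item these two collections of paths have the same set of edges.
\end{itemize}
Both collections are then the collection of connected components of one graph. Hence
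\begin{equation}\label{comp}
\text{above $K$, every path of $\omega^{00}$ coincides with a path of $\omega^{01}$ or of $\omega^{10}$.}
\end{equation}

For $p,q\in P$, the event that $\omega^{00}_p$ and $\omega^{01}_q$ are tail equivalent is $\Z^4$-invariant, so it is null or conull. Let $P_1$ be the set of those $p$ for which it is conull for some $q$. We claim that then $q=p$. Indeed, for almost every $(x,y,y',y'')$, both $\omega_p(x,y)$ and $\omega_p(x,y')$ are tail equivalent to $\omega_q(x,y'')$, and hence to each other. So $\omega^{01}_p$ and $\omega^{01}_q$ are both tail equivalent to $\omega^{00}_p$. Distinct paths of $\omega^{01}$ are eventually disjoint, so $q=p$.

Let $P_2=P\setminus P_1$. For $p\in P_2$, statement \eqref{comp} shows that $\omega_p^{00}$ is almost surely tail equivalent to some path of $\omega^{10}$. By the same argument, this path is $\omega^{10}_p$. Returning to \eqref{comp} and using disjointness, we see that above the single level $K$,
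\[
\omega^{00}_p=\omega^{01}_p\quad\text{for all }p\in P_1,\qquad\omega^{00}_p=\omega^{10}_p\quad\text{for all }p\in P_2.
\]
By Fubini's theorem we may fix $x'$ and $y'$. The maps $\xi(x)=\omega(x,y')|_{P_1}$ and $\zeta(y)=\omega(x',y)|_{P_2}$ then satisfy
\begin{equation}\label{sep}
\omega(x,y)\sim(\xi(x),\zeta(y))\qquad\text{for almost every }(x,y).
\end{equation}

\smallskip
\noindent\textbf{Step 3: the quotient maps.}
Let $N\subseteq\Omega(P_1)$ be a null set, and enlarge it to a $\sim$-invariant null set. By \eqref{sep}, the set $\xi^{-1}(N)\times Y$ agrees almost everywhere with $\{(x,y):\omega(x,y)\in N\times\Omega(P_2)\}$, which is null. Thus $\xi$ pulls null sets back to null sets, and so does $\zeta$. It also follows from \eqref{sep} that $\xi(Tx)\sim\xi(x)$ and $\zeta(Sy)\sim\zeta(y)$ almost everywhere.

There is a unique integer $n(x,y)$ with $\pi(x,y)=[(\xi(x),\zeta(y)),n(x,y)]$. The equivariance of $\pi$ reads
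\begin{align*}
n(Tx,y)&=n(x,y)+1-h(\xi(x),\xi(Tx)),\\
n(x,Sy)&=n(x,y)+1-h(\zeta(y),\zeta(Sy)).
\end{align*}
By the first equation, $n(x,y)-n(x,y'')$ is a $T$-invariant function of $x$, and therefore does not depend on $x$. Hence $n(x,y)=n_1(x)+n_2(y)$ almost everywhere, for some measurable integer-valued $n_1$ and $n_2$. Put
\[
\sigma_1(x)=[\xi(x),n_1(x)],\qquad\sigma_2(y)=[\zeta(y),n_2(y)].
\]
The two equations say that $\sigma_1T=U(P_1)\sigma_1$ and $\sigma_2S=U(P_2)\sigma_2$. So $\sigma_1$ and $\sigma_2$ are quotient maps, and $\pi=J\circ(\sigma_1\times\sigma_2)$.

\smallskip
\noindent\textbf{Step 4: the case of an isomorphism.}
Assume now that $\pi$ identifies $W(P)$ with the space of ergodic components of $T\times S^{-1}$. By Lemma \ref{join}, a Borel section of the countable-to-one map $J$ gives a fundamental domain $\Delta$ for the free action of $U(P_1)\times U(P_2)^{-1}$. Then $\Delta'=(\sigma_1\times\sigma_2)^{-1}(\Delta)$ is a fundamental domain for $T\times S^{-1}$. It is therefore a model for the space of ergodic components, and $\pi$ is injective on it, off a null set.

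Hence $\sigma_1\times\sigma_2$ is essentially injective on $\Delta'$. It maps the translates of $\Delta'$ equivariantly into the disjoint translates of $\Delta$, so it is essentially injective on $X\times Y$. By Fubini's theorem, $\sigma_1$ and $\sigma_2$ are isomorphisms.
\end{proof}

Lemma \ref{box} also allows us to tell these transformations apart.

\begin{proposition}\label{iso}
Let $P$ and $P'$ be populations in the same weighted graph. If $U(P)\simeq U(P')$, there are $\omega\in\Omega(P)$ and $\omega'\in\Omega(P')$ which, above some level, both consist of vertex-disjoint paths and have the same set of edges.
\end{proposition}

\begin{proof}
Let $\sigma:W(P)\to W(P')$ be an isomorphism, and use primes for the objects attached to $P'$. After composing $\sigma$ with a power of $U(P')$, we may assume that $G=E\cap\sigma^{-1}(E')$ has positive measure. Put $\alpha(z)=\Phi(\omega(z))$ and $\beta(z)=\Phi'(\omega'(\sigma z))$. If $z$ and $z'=U(P)^az$ lie in $G$, then \eqref{return}, \eqref{hphi} and \eqref{diss} give
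\[
\alpha(z)+\beta(z')=\alpha(z')+\beta(z).
\]
Apply Lemma \ref{box} with $Y$ a single point and $\Psi=(\alpha,\beta)$. As in Step 1, the identity holds above some level for almost every pair $(z,z')$. By Lemma \ref{generic}(i), above some level $\alpha(z)$ and $\alpha(z')$ have disjoint supports, and so do $\beta(z)$ and $\beta(z')$. There the identity forces $\alpha(z)=\beta(z)$.
\end{proof}

\begin{corollary}\label{factors}
Let $P$ be a non-empty population.
\begin{enumerate}
\item[(i)] If $P=P_1\sqcup P_2$ with both parts non-empty, then $M(P)\simeq M(P_1)\otimes M(P_2)$.
\item[(ii)] If $M(P)\simeq N_1\otimes N_2$, there is a partition $P=P_1\sqcup P_2$ such that $N_i\simeq M(P_i)$ if $P_i\neq\emptyset$, and $N_i$ is semifinite if $P_i=\emptyset$.
\item[(iii)] Neither $M(P)$ nor any of its tensor factors of type $III$ is ITPFI.
\item[(iv)] If $P$ consists of one particle, then every factor whose flow of weights has $U(P)^\sharp$ as a quotient is $III$-prime.
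\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) follows from Lemmas \ref{join} and \ref{susp}(i), together with (F1) and (F2).

(ii) By (F1) and Lemma \ref{susp}, the flows of weights of $N_1$ and $N_2$ are suspensions $T^\sharp$ and $S^\sharp$, with $T\otimes S\simeq U(P)$. By Theorem \ref{split}, they are $U(P_1)^\sharp$ and $U(P_2)^\sharp$. Tensor factors of an injective factor are injective, so (F1) and (F2) give the conclusion.

(iii) By (ii) and (F3), it suffices to show that $F=U(P)^\sharp$ is not AT for any non-empty $P$. Let $\pi$ be the canonical map from the square of the space of $F$ to the space of $F\otimes F$. For any measure $f$ as in (F3),
\[
\pi_*(F_sf\times F_tf)=(F\otimes F)_{s+t}\,\pi_*(f\times f),
\]
and this is symmetric in $s$ and $t$. If $F$ were AT, it would follow that $\pi_*(g\times g')=\pi_*(g'\times g)$ for all absolutely continuous $g$ and $g'$. Thus $\pi(z,z')=\pi(z',z)$ almost everywhere. By Lemma \ref{join}, however, $\pi(z,z')$ determines the orbit of $z$. So almost every two points would lie in the same orbit, whereas $F$ is properly ergodic.

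(iv) Such a factor has a properly ergodic flow of weights, so it is of type $III$. Suppose it is $N_1\otimes N_2$. By Lemma \ref{susp} and Theorem \ref{split}, the flow of weights of one of the $N_i$ is $S^\sharp$, where $S$ has the translation on $\Z$ as a quotient. The preimage of $0$ is a wandering set for $S$ whose translates cover the space. By ergodicity it is an atom. Hence $S^\sharp$ is the translation on $\R$, and this $N_i$ is semifinite.
\end{proof}

\section{$T_\theta$ is prime and has Krieger's property A}

For $k\geqslant1$ let $V_k=\{0,1\}^k\times\{1,\dots,2^k\}$, and join every vertex of $V_k$ to every vertex of $V_{k+1}$ by one edge. For an edge $e$, let $\varepsilon(e)\in\{0,1\}$ be the parity of the second coordinate of its source.

We define the weights by induction on the level. Let $e_1,\dots,e_{r}$, where $r=r(k)$, be the edges with source in $V_k$. Let $a_k$ be one plus the total weight of all edges with source at a lower level. Put
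\[
L_k=5^{r+2}a_k,\qquad w(e_i)=5^ia_k+\varepsilon(e_i)L_k.
\]
To check \eqref{diss}, take $d\neq0$ and let $k$ be the highest level carrying a source of an edge with $d(e)\neq0$. This level contributes $a_kn$, where
\[
n=\sum_id(e_i)5^i+5^{r+2}\sum_id(e_i)\varepsilon(e_i).
\]
The first sum is non-zero and has absolute value less than $5^{r+1}$, so $n$ is a non-zero multiple of $5$. The lower levels contribute less than $2a_k$ in absolute value. Thus \eqref{diss} holds.

For $\theta\in\{0,1\}^{\N}$, let $\theta|k$ be its prefix of length $k$. The \emph{particle of type $\theta$ born at level $b$} is the random path with vertices $(\theta|k,i_k)$, $k\geqslant b$, where the $i_k$ are independent and uniform on $\{1,\dots,2^k\}$. A family of such particles, of which $j(k)$ are born at levels at most $k$, is a population as soon as $\sum_kj(k)^22^{-k}<\infty$. Let $p_\theta$ be the particle of type $\theta$ born at level $1$.

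We now describe $T_\theta$ by an AF-measure on a Bratteli diagram. The vertices at level $k\geqslant1$ are the $(\theta|k,i)$. A root is joined to each of the two vertices of level $1$ by an edge of probability $1/2$. Each edge $e$ from $(\theta|k,i)$ to $(\theta|(k+1),i')$ is replaced by $2^{w(e)}$ parallel copies, each with transition probability $2^{-(k+1)-w(e)}$. Let $(X_\theta,\mu)$ be the resulting path space. Its tail relation is hyperfinite, and we let $T_\theta$ be a transformation which generates it.

\begin{lemma}\label{Ttheta}
$T_\theta$ is ergodic, its associated flow is $U(\{p_\theta\})^\sharp$, and it has property A.
\end{lemma}

\begin{proof}
A point $x\in X_\theta$ consists of a path $\omega$ of $p_\theta$ together with a choice of a copy of each of its edges. The path $\omega$ has law $m_{p_\theta}$. Given $\omega$, the copies are independent and uniform. For tail equivalent points $x$ and $x'$ lying over $\omega$ and $\omega'$,
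\[
\log D(x,x')=-h(\omega,\omega')\log2.
\]
Consider a function on $X_\theta\times\R$ which is invariant under the relation defining the associated flow. It is unchanged when finitely many copies are changed, so by the zero--one law it depends only on $(\omega,t)$. The associated flow is therefore the translation on the quotient of $\Omega_{p_\theta}\times\R$ by $(\omega,t)\sim(\omega',t-h(\omega,\omega')\log2)$. This is $U(\{p_\theta\})^\sharp$. Since this flow is ergodic, so is $T_\theta$.

Let $B\subseteq X_\theta$ have positive measure and let $k\geqslant2$. Given $x$, form a random point $x'$ as follows. Choose $i_k$ afresh, uniformly, and then choose uniformly copies of the two new edges adjacent to level $k$. Leave everything else unchanged. If $x$ has law $\mu$, so does $x'$. Approximating $B$ by finite unions of cylinders, we see that the probability that $x\in B$ and $x'\notin B$ tends to $0$ as $k\to\infty$.

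With probability $1/2$, independently of $x$, the parity of $i_k$ changes. In that case
\[
\big|\,|h(\omega,\omega')|-L_k\big|\leqslant5^{r(k)}a_k+a_k<L_k/2.
\]
Take $\delta=1$ and $e^{s_k}=L_k\log2$. Then $\liminf_k\mu(K(B,s_k))\geqslant\mu(B)/2$, so property A holds with $\eta=1/3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Lemma \ref{Ttheta} and (F2), $T_\theta$ is of type $III_0$, it has property A, and $M_\theta\simeq M(\{p_\theta\})$. By Corollary \ref{factors}(i),
\[
M_{\theta_1}\otimes\cdots\otimes M_{\theta_n}\simeq M(P),\qquad P=(p_{\theta_1},\dots,p_{\theta_n}).
\]
Parts (i) and (iii) now follow from Corollary \ref{factors}(ii) and (iii).

For (ii), let $P'=(p_{\theta'_1},\dots,p_{\theta'_l})$ and suppose that $M(P)\simeq M(P')$. By Lemma \ref{susp}(ii), $U(P)\simeq U(P')$. In the families given by Proposition \ref{iso}, count the vertices of level $k$ with a given first coordinate. For all large $k$, the lists $(\theta_j|k)_{j\leqslant n}$ and $(\theta'_j|k)_{j\leqslant l}$ then agree up to order. Hence so do $(\theta_j)$ and $(\theta'_j)$. The converse is clear.
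\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
All particles in this proof have one fixed type $\theta$. First observe that moving the birth level of one particle from $b$ to $b'>b$ does not change $U(P)$. Indeed, restricting $\Omega(P)$ to a subset of positive measure does not change $W(P)$. If we prescribe the vertices of that particle up to level $b'$, the two populations give the same measured relation and the same cocycle. Consequently, $U(P)$ depends only on the numbers $j_P(k)$ of particles born at levels at most $k$, for large $k$.

Let $j(k)$ be the largest factorial not exceeding $k$. For a positive rational $r$, the sequence $rj(k)$ is non-decreasing and eventually integer-valued. Choose a population $P_r$ with $j_{P_r}(k)=rj(k)$ for all large $k$, and put $Q_r=M(P_r)$.

The populations $P_r\sqcup P_s$ and $P_{r+s}$ have the same counts for large $k$. Hence $Q_r\otimes Q_s\simeq Q_{r+s}$. If $Q_r\simeq Q_s$, then Proposition \ref{iso} gives $rj(k)=sj(k)$ for large $k$, so $r=s$. The last assertion is Corollary \ref{factors}(iii).
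\end{proof}

\section{Every properly ergodic flow has a prime time change}

\begin{proposition}\label{tower}
Let $T$ be an ergodic transformation of a non-atomic probability space $(\Omega,m)$. There are a weighted graph and a population $P$ with one particle such that $U(P)$ is a tower over $T$.
\end{proposition}

\begin{proof}
Choose sets $\Omega=B_0\supseteq B_1\supseteq\cdots$ of positive measure with empty intersection. Since $T$ is conservative and ergodic, we may assume that every orbit visits each $B_k$ infinitely often in both directions. Choose also an increasing sequence of finite partitions $\mathcal Q_k$ which separates points.

Let $V_0=\{\Omega\}$. Inductively, choose a countable partition $V_k$ of $B_k$ such that, for every $v\in V_k$:
\begin{itemize}
\item the return time to $B_k$ is a constant $n_v$ on $v$;
\item for $0\leqslant i<n_v$, the set $T^iv$ lies in one atom of $\mathcal Q_k$, and it is either disjoint from $B_{k-1}$ or contained in one atom of $V_{k-1}$;
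\item the column $\bigcup_{0\leqslant i<n_v}T^iv$ has measure at most $2^{-k}$.
\end{itemize}
The last condition is obtained by further subdivision, since $m$ is non-atomic. For each $i<n_v$ with $T^iv\subseteq B_{k-1}$, draw an edge to $v$ from the atom of $V_{k-1}$ which contains $T^iv$. Order the edges into $v$ by $i$.

Let $\beta_k(\omega)$ be the last visit of the orbit of $\omega$ to $B_k$ at a time $\leqslant0$. We assign to $\omega$ the path whose $k$-th vertex is the atom containing $\beta_k(\omega)$ and whose $k$-th edge is given by the visit $\beta_{k-1}(\omega)$. The first $k$ edges of this path carry exactly the following information: the column of stage $k$ containing $\omega$, and the height of $\omega$ in it. In particular, the path determines $\omega$.

If the paths of $\omega$ and $\omega'$ agree above level $k$, then moving $\omega$ within its column to the height of $\omega'$ gives a point with the same path as $\omega'$. So $\omega'$ is in the orbit of $\omega$. Conversely, if $T\omega\notin B_k$, the paths of $\omega$ and $T\omega$ agree above level $k$. Thus tail equivalence is the orbit relation of $T$, and we have defined a particle. It satisfies \eqref{sparse}, because level $k$ contributes at most $2^{-k}$ to the sum.

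Consider the partial order on edges generated by the orders of the edges into each vertex, and by declaring $e<e'$ when $e$ ends at the source of $e'$. Every edge has finitely many predecessors. So there is an enumeration $e_1,e_2,\dots$ of all edges which respects this order. Put $w(e_i)=5^i$.

Given $\omega$, let $k$ be the least integer with $T\omega\notin B_k$. The $k$-th edge $e_n$ of $T\omega$ is the successor of the $k$-th edge of $\omega$. Hence the first $k$ edges of $\omega$ all precede $e_n$, and
\[
h(\omega,T\omega)\geqslant5^n-\sum_{i<n}5^i>0.
\]
By the definition of $W(P)$, the transformation $U(P)$ is the tower over $T$ with height function $h(\omega,T\omega)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By the theorem of Krengel and Kubo (see \cite[Section 2]{DS}), a properly ergodic flow is built under a function over an ergodic transformation $T$ of a non-atomic space. Let $P$ be given by Proposition \ref{tower}. The flow $F=U(P)^\sharp$ is built over the same $T$, under the function $h(\omega,T\omega)\log2$. It is therefore a time change of the given flow, and Corollary \ref{factors}(iv) applies to it.
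\end{proof}

The flows of Theorem \ref{A} preserve an infinite measure, and the proof depends on the sparseness of their return times. It does not decide whether a flow with an invariant probability measure, such as a Bernoulli flow, can give a $III$-prime factor. For transformations, Theorem \ref{A} yields the following strengthening of the main result of \cite{Mu}.

\begin{corollary}
There is a continuum of pairwise non orbit equivalent ergodic transformations of type $III_0$ with property A, none of whose orbit relations is a product of two ergodic relations of type $III$.
\end{corollary}

\end{document}
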